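\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\numberwithin{equation}{section}

\newtheorem*{main}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]

\def\A{{\mathbb A}}
\def\F{{\mathbb F}}
\def\Q{{\mathbb Q}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cV{{\mathcal V}}
\def\cY{{\mathcal Y}}
\def\fl{{\mathfrak l}}
\def\fn{{\mathfrak n}}
\def\fu{{\mathfrak u}}
\def\one{{\mathbf 1}}
\def\Tord{\T^{\mathrm{ord}}}
\def\Tss{\T^{\mathrm{ss}}}
\def\Lss{\Lambda^{\mathrm{ss}}}

\DeclareMathOperator{\Eis}{Eis} \DeclareMathOperator{\Ext}{Ext}
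\DeclareMathOperator{\Fr}{Fr}   \DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom} \DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic} \DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{On $p$-adic Hecke Algebras over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a global function field of characteristic $p$. Let $\T$ be the $p$-adic Hecke algebra of the cusp forms on $\GL_n$ over $k$ which are unramified outside a fixed non-empty finite set of places. We prove that the ordinary part of $\T$ is the Iwasawa algebra of the diagonal torus modulo $n-1$ Stickelberger elements, and that the supersingular part is a power series ring. It follows that every indecomposable convergent $F$-isocrystal on a curve over a finite field is $p$-adically automorphic, after a constant twist and the removal of finitely many points.
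\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

We determine the $p$-adic systems of Hecke eigenvalues of cusp forms on $\GL_n$ over a function field of characteristic $p$, disregarding finitely many places. The answer is given by the Stickelberger element. The main conjecture, proved by Crew \cite{cr1} for characters and by Kueh, Lai and Tan \cite{klt} for the class groups of $\Z_p^d$-extensions, interprets the zeros of this element through abelian class field theory. We show that the same zeros make up the ordinary spectrum of the cuspidal Hecke algebra. One half of the proof rests on the main conjecture and on Abe's Langlands correspondence \cite{abe}. The other half uses an Eisenstein series which, modulo the Stickelberger elements, tends $p$-adically to zero at the cusps.

Let $k$ be the function field of a smooth projective geometrically connected curve $X$ of genus $g$ over $\F_q$, where $q$ is a power of $p$. Fix a non-empty finite set $S$ of places and put $U=X\setminus S$. The letter $w$ always denotes a place in $U$, and $q_w=q^{\deg w}$. A \emph{modulus} $\fn$ is an effective divisor whose support is $S$. Let $\Pic_\fn$ be the group of divisors on $U$ modulo the divisors of functions congruent to $1$ modulo $\fn$. Let $\Gamma_\fn$ be its profinite completion and put $\Gamma=\varprojlim\Gamma_\fn$. This is the Galois group of the maximal abelian extension of $k$ unramified outside $S$, the class $[w]$ being the geometric Frobenius. The Stickelberger element is
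\begin{equation}\label{e:theta}
\theta=\sum_{d\geq 0}\ \sum_{\deg D=d}[D]\ \in\ \Z_p[[\Gamma]],
\end{equation}
where $D$ runs through the effective divisors on $U$. By Riemann--Roch, a class of large degree $d$ in $\Pic_\fn$ contains $q^{d+1-g-\deg\fn}$ such divisors, so the sum converges. Multiplying $\theta$ by the unit $\prod_{w\in T}(1-q_w[w])$ gives the element $\theta_{S,T}$ of Gross \cite{gr} used in \cite{klt}, up to the normalization of Frobenius.

Fix $n\geq 2$ and put $\Lambda=\Z_p[[\Gamma^n]]$. For $\gamma\in\Gamma$ let $\gamma_j\in\Gamma^n$ have $\gamma$ as its $j$th coordinate and $1$ elsewhere. For $0<i<n$ let $\theta_i\in\Lambda$ be the image of $\theta$ under $\gamma\mapsto\gamma_i^{-1}\gamma_{i+1}$. We also need the ring
$$\Lss=\Z_p[[\Gamma]][[\,t_{w,i}\ :\ w\in U,\ 0<i<n\,]]$$
of all formal sums of monomials in the $t_{w,i}$, with the product topology.

Let $\A$ be the adele ring of $k$ and let $K(\fn)\subset\GL_n(\A)$ be the principal congruence subgroup. A \emph{level} is a pair $\fl=(\fn,a)$ in which $a$ is an idele of non-zero degree. Put
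$$Y_\fl=\GL_n(k)\backslash\GL_n(\A)/K(\fn)a^{\Z}.$$
The cusp forms on $Y_\fl$ are supported on a fixed finite set (\cite{ha}), and they are spanned by the $\Z$-valued ones. Let $T_{w,i}$, for $1\leq i\leq n$, be the Hecke operator of the diagonal matrix with $i$ entries equal to a uniformizer at $w$ and the others equal to $1$. Put $T_{w,0}=1$ and
$$P_w(Z)=\sum_{i=0}^n(-1)^iq_w^{i(i-1)/2}\,T_{w,i}\,Z^{n-i}.$$
Let $\cH$ be the polynomial ring over $\Z_p$ in the $T_{w,i}$. Let $\T_\fl$ be its image in the endomorphism ring of the $\Z_p$-valued cusp forms on $Y_\fl$. The levels form a directed system and we put
$$\T=\varprojlim_\fl\T_\fl .$$
This profinite ring is the product of its localizations at the open maximal ideals. Call such an ideal \emph{ordinary} if it contains no $T_{w,i}$, and \emph{supersingular} if it contains every $T_{w,i}$ with $0<i<n$. Let $\Tord$ and $\Tss$ be the corresponding direct factors of $\T$.

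Our result is the following.

\begin{main}
Let $k$ be a global function field of characteristic $p$, let $S$ be a non-empty finite set of places, and let $n\geq2$.
\begin{enumerate}
\item There is a unique isomorphism of topological rings
$$\Lambda/(\theta_1,\dots,\theta_{n-1})\stackrel{\sim}{\longrightarrow}\Tord$$
which carries $\prod_{j=1}^n\bigl(Z-q_w^{j-1}[w]_j\bigr)$ to $P_w(Z)$ for every $w\in U$.
\item The assignment $[w]\mapsto T_{w,n}$, $t_{w,i}\mapsto T_{w,i}$ defines an isomorphism of topological rings $\Lss\simeq\Tss$.
\item An open maximal ideal of $\T$ which is not supersingular contains only finitely many of the $T_{w,i}$.
\end{enumerate}
\end{main}

\noindent
{\bf Remarks}:\quad
Abe's theorem matches cusp forms with irreducible \emph{overconvergent} $F$-isocrystals. The Main Theorem shows what happens when one passes to the $p$-adic closure. The ordinary points of $\T$ correspond exactly to the systems of Frobenius polynomials of the indecomposable \emph{convergent} $F$-isocrystals on $U$ with slopes $0,\dots,n-1$ (Corollary \ref{c:isoc}). We also obtain the list of all cuspidal eigensystems modulo $p$ (Corollary \ref{c:modp}), and the Zariski density of those zeros of $\theta$ which come from classical cusp forms (Corollary \ref{c:dense}). If $|S|\geq 2$, then $\theta$ lies in the augmentation ideal and hence $\Tord\neq0$.

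By (3), a system of eigenvalues which is not supersingular becomes ordinary when $S$ is enlarged. In this sense (1) and (2) cover all systems. We do not compute the local factors of $\T$ which are neither ordinary nor supersingular for the given $S$. Part (2) says that the supersingular eigenvalues $T_{w,i}$, $i<n$, obey no $p$-adic reciprocity law at all, so the arithmetic content lies in (1).

For $\GL_2$ over $\Q$ there are two separate statements which resemble (1). One is the congruence between cusp forms and Eisenstein series modulo the $p$-adic $L$-function, due to Ribet \cite{ri} and Mazur--Wiles \cite{mw}. The other is the density of modular points in deformation spaces, due to Gouv\^ea--Mazur \cite{gm} and B\"ockle \cite{bo1}. In characteristic $p$ the two merge, because an ordinary cusp form has the same eigenvalues as a $p$-adic Eisenstein series. Over function fields, V.~Lafforgue \cite{la} and Drinfeld--Kedlaya \cite{dk} bounded the $p$-adic valuations of Hecke eigenvalues, and (3) is a direct consequence of \cite{dk}. B\"ockle \cite{bo2} attached Galois characters to Drinfeld eigenforms. P\'al \cite{pa} showed that $p$ is not an Eisenstein prime for Drinfeld modular curves of prime level. The cusp forms that we construct are wildly ramified in $S$.

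The paper is arranged as follows. Section \ref{s:end} contains the proof of the Main Theorem and of its corollaries. The injectivity of the two maps is prepared in section \ref{s:eis}, whose main result is Lemma \ref{l:key}. In section \ref{s:isoc} we construct the maps and show that they are surjective. The notation introduced above is used throughout.

\section{The isocrystals and the Stickelberger element}\label{s:isoc}

We first recall the isocrystal of a cusp form and its slope filtration. We then show that each step of this filtration forces a zero of $\theta$.

Lift $X$ to a smooth proper formal curve over $W=W(\F_q)$. Let $A$ be the ring of functions on the open part with underlying space $U$, and let $\Omega$ be its module of continuous differentials. Choose a lift of the absolute Frobenius to $A$, and let $\sigma$ be the power of it which lifts $x\mapsto x^q$. Let $L$ be a finite extension of $W[1/p]$, enlarged whenever necessary, with ring of integers $\cO$. We normalize the valuation by $\ord(q)=1$.

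An \emph{isocrystal} will mean a convergent $F$-isocrystal on $U$ with coefficients in $L$. It is a finite projective $A\otimes_WL$-module $M$ with a connection $\nabla$ and a horizontal $\sigma$-linear map $\Phi$ inducing an isomorphism $\sigma^*M\simeq M$ (see \cite{ke2}, \S2). The unit object is $\one$. We call $M$ \emph{indecomposable} if it is so over every finite extension of $L$. Let $\Phi_w$ be the linear map induced by $\Phi^{\deg w}$ on the fibre at $w$. The slopes at $w$ are the valuations of its eigenvalues, divided by $\deg w$. For $M$ of rank $n$ define $a_{w,i}(M)\in L$ by
$$\det(Z-\Phi_w)=\sum_{i=0}^n(-1)^iq_w^{i(i-1)/2}\,a_{w,i}(M)\,Z^{n-i}.$$
The slopes at $w$ are $0,1,\dots,n-1$ if and only if all the $a_{w,i}(M)$ are units.

\subsection{Some consequences of Abe's theorem}

The Hecke operators are normal for the Petersson product. Hence $\T_\fl$ is reduced, as well as finite and flat over $\Z_p$. A \emph{classical eigensystem} is a homomorphism $\pi:\T_\fl\to\cO$ of $\Z_p$-algebras, for some $\fl$ and $L$. These are the eigensystems of the cuspidal automorphic representations which are unramified on $U$ and have central character of finite order.

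\begin{theorem}[Abe, Kedlaya]\label{t:abe}
For each classical eigensystem $\pi$ there is an indecomposable isocrystal $M$ of rank $n$ with $a_{w,i}(M)=\pi(T_{w,i})$ for all $w$ and $i$.
\end{theorem}

Indeed, \cite{abe}, Theorem 4.2.2, gives an irreducible overconvergent $F$-isocrystal on $U$ whose Frobenius eigenvalues are the Satake parameters. We twist it by the constant $q^{(n-1)/2}$. It stays indecomposable in the convergent category because the restriction functor is fully faithful (\cite{ke1}, Theorem 1.1). Note that $\det M$ has slope $n(n-1)/2$.

We also use the following facts. They are stated in the references for coefficients in $\Q_p$, and extend to $L$ by restriction of scalars.

\begin{theorem}\label{t:slopes}
\begin{enumerate}
\item {\rm (\cite{cr2}, Theorem 2.1)} Isocrystals of rank one and slope $0$ correspond to continuous characters $\psi:\Gamma\to\cO^\times$, by $\Phi_w=\psi([w])$.
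\item {\rm (\cite{ka}; see \cite{ke2}, Theorem 3.12 and Corollary 4.2)} The Newton polygon of $M$ at $w$ lies on or above the generic one, has the same end points, and equals it for almost all $w$. If it is the same for all $w$, then $M$ has a filtration whose graded pieces have a single slope each, in increasing order.
\item {\rm (\cite{dk}, Theorems 1.1.5 and 2.2.3)} If $M$ is indecomposable, then consecutive generic slopes differ by at most $1$, and $M$ stays indecomposable on every dense open subset of $U$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{c:dich}
Let $M$ be indecomposable of rank $n$, with $\det M$ of slope $n(n-1)/2$. Then $a_{w,n}(M)=\chi([w])$ for a continuous character $\chi$ of $\Gamma$, and one of the following holds.
\begin{enumerate}
\item[(a)] The slopes of $M$ are $0,\dots,n-1$ at almost all $w$.
\item[(b)] There is $\epsilon>0$ with $\ord a_{w,i}(M)\geq\epsilon\deg w$ for all $w$ and $0<i<n$.
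\end{enumerate}
\end{corollary}

\begin{proof}
The first claim is Theorem \ref{t:slopes} (1) for a twist of $\det M$. Let $s_1\leq\dots\leq s_n$ be the generic slopes and put $\epsilon_i=\sum_{j\leq i}(s_j-j+1)$. By Theorem \ref{t:slopes} (3) the sequence $\epsilon_i$ is concave, and $\epsilon_0=\epsilon_n=0$. So either it is zero, which gives (a), or it is positive for $0<i<n$. In the second case (b) holds, since $\ord a_{w,i}(M)\geq\epsilon_i\deg w$ by Theorem \ref{t:slopes} (2).
\end{proof}

\subsection{Extensions of isocrystals}\label{subs:ext}

The map $\sigma$ is finite and flat of degree $q$. It has a trace map $\Tr$ on the de Rham complex $A\to\Omega$ (see \cite{mow}, \S8). This map commutes with $d$, and
$$\Tr(\sigma(\xi)\eta)=\xi\Tr(\eta),\qquad\Tr(1)=q.$$
We have $\Tr(A)\subset pA$, since the trace of an inseparable field extension is zero. For an isocrystal $M$ define Dwork's operator $\Psi$ on $M$ and on $M\otimes\Omega$ by
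$$\Psi(\Phi(x)\otimes\eta)=q^{-1}x\otimes\Tr(\eta)\qquad(x\in M,\ \eta\in A\text{ or }\Omega).$$
It is functorial in $M$, it commutes with $\nabla$, and $\Psi\Phi=1$.

Suppose that $H$ has rank one and slope $-s$, with $s$ a positive integer. Then $\phi=q^s\Phi$ has slope $0$, so $H$ has a lattice $H_0$ with $\phi:\sigma^*H_0\simeq H_0$. We have
\begin{equation}\label{e:kappa}
\Psi=q^{s-1}\kappa,\qquad\text{where}\quad\kappa(\phi(x)\otimes\eta)=x\otimes\Tr(\eta).
\end{equation}
The operator $\kappa$ preserves $H_0\otimes\Omega$ and maps $H_0$ into $pH_0$. Hence $1-\Psi$ is bijective on $H$, and if $s\geq2$ it is also bijective on $H\otimes\Omega$.

The next lemma is a variant of the computation in \cite{dk}, \S3.

\begin{lemma}\label{l:ext}
Let $H$ be a successive extension of isocrystals of rank one whose slopes are negative integers. Then, functorially in $H$,
$$\Ext^1(\one,H)\simeq(H\otimes\Omega)^{\Psi=1}.$$
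\end{lemma}

\begin{proof}
Let $\tilde H$ be an extension of $\one$ by $H$. The element $1\in\one$ is fixed by $\Psi$, and $1-\Psi$ is bijective on $H$. So $1$ has a unique $\Psi$-fixed lift $e\in\tilde H$. We send $\tilde H$ to $\nabla e$. This map is additive and functorial.

Suppose that $\nabla e=0$. The horizontal sections of $\tilde H$ form a finite-dimensional $L$-space stable under $\Phi$ and $\Psi$. On it $\Psi\Phi=1$ implies $\Phi\Psi=1$. Thus $\Phi e=\Phi\Psi e=e$, and the extension splits.

Conversely, let $\omega\in H\otimes\Omega$ be fixed by $\Psi$. The map $\Phi$ is a quasi-isomorphism of the de Rham complex of $H$. This holds in slope $0$ by \cite{dk}, Lemma 3.2.3, and it is preserved by constant twists and extensions. So $\Psi$ is inverse to $\Phi$ on cohomology, and $\Phi\omega-\omega=\nabla b$ for some $b\in H$. Since $\nabla\Psi b=0$, we may replace $b$ by $b-\Phi\Psi b$ and assume $\Psi b=0$. The formulas $\nabla e=\omega$ and $\Phi e=e+b$ now define an extension of $\one$ by $H$ in which $\Psi e=e$.
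\end{proof}

\subsection{The zeros of the Stickelberger element}

Let $\psi:\Gamma\to\cO^\times$ be a continuous character. Let $\cG$ be the lisse $\cO$-sheaf on $U$ on which the geometric Frobenius at $w$ acts by $\psi([w])$. Put $\bar U=U\otimes\bar\F_q$. The groups $H^i_c(\bar U,\cG/p^m)$ are finite, and they vanish for $i\neq1$ because $U$ is affine and $\bar X$ has $p$-cohomological dimension at most one. Hence $V=H^1_c(\bar U,\cG)$ is a finite free $\cO$-module and $V/p^m=H^1_c(\bar U,\cG/p^m)$. We need the main conjecture in the following form.

\begin{theorem}[Crew \cite{cr1}, Emerton--Kisin \cite{ek}]\label{t:crew}
The series $\prod_w(1-\psi([w])u^{\deg w})^{-1}$ is the product of $\det(1-u\Fr\mid V)$ and a power series which converges and has no zero on the closed unit disc.
\end{theorem}

Taking $u=1$, we see that $\psi(\theta)=0$ if and only if $V/(1-\Fr)V$ is infinite.

\begin{lemma}\label{l:zero}
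Let $H$ be the isocrystal of rank one with $\Phi_w=q_w^{-1}\psi([w])^{-1}$. Then $\Ext^1(\one,H)\neq0$ if and only if $\psi(\theta)=0$.
\end{lemma}

\begin{proof}
Let $(N,\phi)$ be the invertible $A\otimes_W\cO$-module attached to $\cG$, so that
\begin{equation}\label{e:as}
0\longrightarrow\cG/p^m\longrightarrow N/p^m\stackrel{1-\phi}{\longrightarrow}N/p^m\longrightarrow0
\end{equation}
is exact on the \'etale site of $U$. We may take $H_0=N^\vee$. By Lemma \ref{l:ext} and (\ref{e:kappa}), we must decide when $\kappa$ has a non-zero fixed vector in $N^\vee\otimes\Omega$.

For $v\in S$, expansion in a local parameter $t$ embeds $A$ in the $p$-adic completion $A_v$ of $W(\F_v)((t))$. The maps $\sigma$ and $\Tr$ extend to $A_v$, and $\Tr$ preserves the residue, taken with values in $W$. Put
$$Q_m=\operatorname{coker}\Bigl(N/p^m\hookrightarrow\bigoplus_{v\in S}(N\otimes_AA_v)/p^m\Bigr).$$
By Serre duality the sum of the residues at $S$ gives an isomorphism
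$$Q_m\simeq\Hom_\cO(N^\vee\otimes\Omega,\ \cO/p^m).$$
Under it $\phi$ is the transpose of $\kappa$, since $\Tr\langle\phi(x),\omega\rangle=\langle x,\kappa\omega\rangle$.

Apply (\ref{e:as}) over $U$ and over each $k_v$ to the triangle
$$R\Gamma_c(U,\cG/p^m)\longrightarrow R\Gamma(U,\cG/p^m)\longrightarrow\bigoplus_{v\in S}R\Gamma(k_v,\cG/p^m).$$
We find that the first term is the complex $1-\phi:Q_m\to Q_m$, placed in degrees $1$ and $2$. Together with the Hochschild--Serre sequence this gives
$$Q_m/(1-\phi)Q_m\simeq H^2_c(U,\cG/p^m)\simeq V/(p^m,1-\Fr)V.$$
Taking duals, and then the limit over $m$, we obtain
$$(N^\vee\otimes\Omega)^{\kappa=1}\simeq\Hom_\cO\bigl(V/(1-\Fr)V,\ \cO\bigr).$$
The lemma now follows from Theorem \ref{t:crew}.
\end{proof}

\begin{lemma}\label{l:indec}
Let $\chi_1,\dots,\chi_n:\Gamma\to\cO^\times$ be continuous characters. The following are equivalent.
\begin{enumerate}
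\item There is an indecomposable isocrystal $M$ such that, for all $w$,
$$\det(Z-\Phi_w)=\prod_{j=1}^n\bigl(Z-q_w^{j-1}\chi_j([w])\bigr).$$
\item We have $(\chi_i^{-1}\chi_{i+1})(\theta)=0$ for $0<i<n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G_j$ be the isocrystal of rank one with $\Phi_w=q_w^{j-1}\chi_j([w])$. Suppose that $M'$ is filtered with graded pieces $G_1,\dots,G_i$, and $M''$ with graded pieces $G_{i+1},\dots,G_r$, in this order. Then $\mathcal Hom(M'',M')$ surjects onto $\mathcal Hom(G_{i+1},G_i)$. The kernel $H$ is built from rank one pieces of slope at most $-2$, so $1-\Psi$ is bijective on $H\otimes\Omega$. By Lemma \ref{l:ext},
\begin{equation}\label{e:adjacent}
\Ext^1(M'',M')\stackrel{\sim}{\longrightarrow}\Ext^1(G_{i+1},G_i).
\end{equation}
By Lemma \ref{l:zero} this group is non-zero exactly when $(\chi_i^{-1}\chi_{i+1})(\theta)=0$.

Assume (1). By Theorem \ref{t:slopes} there is a filtration $M_1\subset\dots\subset M_n=M$ with graded pieces $G_j$. The extension of $M/M_i$ by $M_i$ does not split, and (2) follows.

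Assume (2). Put $M_0=0$ and $M_1=G_1$. Using (\ref{e:adjacent}), choose inductively an extension $M_{i+1}$ of $G_{i+1}$ by $M_i$ such that $M_{i+1}/M_{i-1}$ does not split. An idempotent endomorphism of $M=M_n$ preserves the filtration, since there are no non-zero maps between different slopes. It acts on each $G_j$ by $0$ or $1$. It must act in the same way on $G_i$ and $G_{i+1}$, for otherwise it would split $M_{i+1}/M_{i-1}$. So it is $0$ or $1$. The same holds after enlarging $L$, and (1) follows.
\end{proof}

\subsection{The two surjections}

Define $\Z_p$-algebra homomorphisms $\lambda:\cH\to\Lambda$ and $\mu:\cH\to\Lss$ by
\begin{equation}\label{e:lambda}
\lambda(T_{w,i})=\sum_{\substack{J\subset\{1,\dots,n\}\\|J|=i}}q_w^{\ell(J)}\prod_{j\in J}[w]_j,\qquad\ell(J)=\sum_{j\in J}j-\frac{i(i+1)}2,
\end{equation}
and by $\mu(T_{w,n})=[w]$, $\mu(T_{w,i})=t_{w,i}$ for $0<i<n$. Formula (\ref{e:lambda}) says that $\lambda(P_w(Z))=\prod_j(Z-q_w^{j-1}[w]_j)$. Observe that
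$$\lambda(T_{w,i})\equiv[w]_1\cdots[w]_i\pmod p.$$
So each $\lambda(T_{w,i})$ is a unit. The elements $[w]_1\cdots[w]_i$ generate every finite quotient of $\Gamma^n$, so by Nakayama's lemma $\lambda$ has dense image. The image of $\mu$ is also dense. We write $\bar\Lambda=\Lambda/(\theta_1,\dots,\theta_{n-1})$. This is a profinite ring, because a finitely generated ideal of a compact ring is closed.

\begin{lemma}\label{l:surj}
There are continuous surjective ring homomorphisms
$$\rho:\bar\Lambda\longrightarrow\Tord,\qquad\rho^{\mathrm{ss}}:\Lss\longrightarrow\Tss$$
such that $\rho\circ\lambda$ and $\rho^{\mathrm{ss}}\circ\mu$ are the natural maps from $\cH$.
\end{lemma}

\begin{proof}
Such maps are unique by density, so it is enough to construct them at each level $\fl$. For $L$ large, $\Tord_\fl$ is a closed subring of a finite product $\prod_\pi\cO$ over classical eigensystems, and so is $\Tss_\fl$.

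Let $\pi$ be ordinary. The isocrystal of Theorem \ref{t:abe} has slopes $0,\dots,n-1$ at every $w$. Its slope filtration gives continuous characters $\chi_1,\dots,\chi_n$ as in Lemma \ref{l:indec} (1). They define a continuous homomorphism $\chi_\pi:\Lambda\to\cO$ with $\chi_\pi\circ\lambda=\pi$, and $\chi_\pi(\theta_i)=0$ by that lemma. The map $(\chi_\pi)_\pi$ carries the dense subring $\lambda(\cH)$ onto $\Tord_\fl$, so its image is $\Tord_\fl$. This gives $\rho$.

If $\pi$ is supersingular, then its isocrystal falls under case (b) of Corollary \ref{c:dich}. Hence in $\Tss_\fl$ the elements $T_{w,i}$, $0<i<n$, are topologically nilpotent and tend to $0$ as $\deg w\to\infty$. In a finite quotient of $\Tss_\fl$ almost all monomials in them therefore vanish. The operator $T_{w,n}$ is translation by the class of $w$ in the finite group $\Pic_\fn/a^\Z$. This gives $\rho^{\mathrm{ss}}$.
\end{proof}

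\section{The Eisenstein series}\label{s:eis}

To prove that $\rho$ and $\rho^{\mathrm{ss}}$ are injective we need a supply of $\T$-modules. We first show that every finitely supported function modulo $p^m$ provides one. Then we construct such functions.

\subsection{Congruences with cusp forms}

Congruences modulo $p^m$ with forms which are supercuspidal above $p$ were found for number fields by Scholze \cite{sch}, Emerton--Pa\v sk\=unas \cite{ep} and Fintzen--Shin \cite{fs}. The next lemma adapts their idea to characteristic $p$ and combines it with the usual Poincar\'e series.

\begin{lemma}\label{l:dense}
Let $f:Y_\fl\to\Z$ have finite support and let $m\geq1$. Then $f$ is congruent modulo $p^m$ to a $\Z$-valued cusp form of some deeper level.
\end{lemma}

\begin{proof}
Write $\fl=(\fn,a)$ and $\Delta=\GL_n(k)a^\Z$. Fix $v\in S$, with valuation ring $\cO_v$ and uniformizer $\varpi$. For $r$ large put $K_r=1+\varpi^rM_n(\cO_v)$. Let $K'$ be the normal subgroup of $K(\fn)$ obtained by replacing the factor at $v$ by $K_r$. Each group $\Delta\cap yK(\fn)y^{-1}$ is a finite subgroup of $\GL_n(k)$. So we can take $r\geq m$ with $\Delta\cap yK'y^{-1}=1$ for all $y$ in the support of $f$. Then $f$ is a finite $\Z$-linear combination of functions
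\begin{equation}\label{e:poincare}
x\longmapsto\sum_{\delta\in\Delta}1_{K'}(y^{-1}\delta x).
\end{equation}

Choose $\beta\in M_n(\cO_v)$ whose characteristic polynomial is irreducible modulo $\varpi$. Since $r\geq m$, the map
$$\tau:K_r\longrightarrow\cO_v/\varpi^m,\qquad1+\varpi^rz\longmapsto\tr(\beta z),$$
is a homomorphism. Let $1+\fu$ be the unipotent radical of any proper parabolic subgroup of $\GL_n(k_v)$. The reduction of $\fu\cap M_n(\cO_v)$ is the nilradical of a proper parabolic subalgebra of $M_n(\F_v)$, and its orthogonal for the trace form is that subalgebra. The reduction of $\beta$ lies in no such subalgebra. Therefore $\tau$ is surjective on $K_r\cap(1+\fu)$.

Put $\varphi=1_{K_r}-|\cO_v/\varpi^m|\cdot1_{\ker\tau}$. Then $\varphi\equiv1_{K_r}\pmod{p^m}$. A coset of $1+\fu$ meets $K_r$ in the empty set or in a coset of $K_r\cap(1+\fu)$, on which $\tau$ is equidistributed. So $\varphi$ has integral zero over every coset of every such unipotent radical.

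Replace the factor $1_{K_r}$ of $1_{K'}$ by $\varphi$ in (\ref{e:poincare}). The function does not change modulo $p^m$. Its constant term along a proper parabolic subgroup, with unipotent radical $N$, unfolds into a sum of integrals over cosets of conjugates of $N(\A)$. In each of them the factor at $v$ is zero. So the new function is a cusp form.
\end{proof}

For a finite abelian $p$-group $R$ let $\cC(R)$ be the union over all $\fl$ of the groups of finitely supported functions $Y_\fl\to R$. It is an $\cH$-module.

\begin{corollary}\label{c:module}
The action of $\cH$ on any subquotient of $\cC(R)$ extends uniquely to a continuous action of $\T$, for the discrete topology on the module.
\end{corollary}

\begin{proof}
By Lemma \ref{l:dense}, each $f\in\cC(R)$ is a finite sum $\sum f_jr_j$ with $r_j\in R$ and with $\Z$-valued cusp forms $f_j$ of one level $\fl'$. So $f$ is killed by the kernel of $\cH\to\T_{\fl'}$ and by a power of $p$.
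\end{proof}

\subsection{The series $\Eis$}

Fix a modulus $\fn$. An \emph{$\fn$-bundle} of rank $r$ is a vector bundle $\cE$ on $X$ with a basis $e_1,\dots,e_r$ of $\cE|_\fn$. Those of rank one have no non-trivial automorphisms, and they form the group $\Pic_\fn$. For $\fl=(\fn,a)$, Weil's dictionary identifies $Y_\fl$ with the set of $\fn$-bundles of rank $n$ up to twist by powers of $a$. We normalize it so that
$$T_{w,i}f(\cE)=\sum_{\cE'}f(\cE'),\qquad\cE\subset\cE'\subset\cE(w),\quad\dim_{\F_w}\cE'/\cE=i.$$

\begin{definition}
A full flag of subbundles $0=\cE_0\subset\dots\subset\cE_r=\cE$ is \emph{admissible} if each $\cE_j|_\fn$ is spanned by $e_1,\dots,e_j$. Its class is
$$[\cE_\bullet]=(\cE_1/\cE_0,\dots,\cE_r/\cE_{r-1})\in\Pic_\fn^r .$$
\end{definition}

Let $\hat B_r$ be the ring of formal sums $\sum c_xx$, with $x=(x^{(1)},\dots,x^{(r)})\in\Pic_\fn^r$ and $c_x\in\Z_p$, on whose support the partial degrees $\deg(x^{(1)}\cdots x^{(i)})$ are bounded above and the total degree is bounded. Let $B_r$ be the subring in which, for each $m$, almost all $c_x$ are divisible by $p^m$. There is a natural homomorphism $B_r\to\Z_p[[\Gamma_\fn^r]]$. We regard
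$$\theta_i=\sum_{D\geq0}[D]_i^{-1}[D]_{i+1}=\prod_w\bigl(1-[w]_i^{-1}[w]_{i+1}\bigr)^{-1}\qquad(0<i<r)$$
as an element of $B_r$, the product being taken in $\hat B_r$.

The degrees of the subbundles of $\cE$ are bounded above, and there are finitely many of each degree. So we may define elements of $\hat B_r$ by
$$\Eis^0(\cE)=\sum_{\cE_\bullet\ \text{admissible}}[\cE_\bullet],\qquad\Eis(\cE)=\theta_1\cdots\theta_{r-1}\,\Eis^0(\cE).$$
The second series counts points of Drinfeld's compactification of the space of flags (see \cite{bg}).

\begin{lemma}\label{l:eigen}
For $r=n$ we have $T_{w,i}\Eis=\lambda(T_{w,i})\Eis$.
\end{lemma}

\begin{proof}
A modification $\cE'$ of $\cE$ at $w$ has the same admissible flags as $\cE$, when these are viewed in the generic fibre. Fix one of them. Let $J$ be the set of $j$ at which the dimension of $(\cE'/\cE)\cap(\cE_j(w)/\cE_j)$ jumps. Then $[\cE'_\bullet]=[\cE_\bullet]\prod_{j\in J}[w]_j$. The subspaces $\cE'/\cE$ with a given $J$ form a Schubert cell with $q_w^{\ell(J)}$ points. Now compare with (\ref{e:lambda}).
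\end{proof}

\begin{lemma}\label{l:conv}
For every $\fn$-bundle $\cE$ of rank $r$ we have $\Eis(\cE)\in B_r$.
\end{lemma}

\begin{proof}
Let $x\in\Pic_\fn^r$ and put $\cM_j=x^{(1)}\cdots x^{(j)}$. The coefficient $c_x$ of $\Eis(\cE)$ is the number of tuples $(\cE_\bullet,D_1,\dots,D_{r-1})$, consisting of an admissible flag and effective divisors on $U$, such that
$$(\det\cE_j)(-D_j)=\cM_j\quad\text{in }\Pic_\fn\qquad(0\leq j\leq r).$$
Here $D_0=D_r=0$.

Let $0<i<r$ and fix $\cE_j$ and $D_j$ for all $j\neq i$. The possible pairs $(\cE_i,D_i)$ correspond bijectively to the homomorphisms
$$\cM_i\otimes(\det\cE_{i-1})^{-1}\longrightarrow\cE_{i+1}/\cE_{i-1}$$
which send the given basis vector over $\fn$ to $e_i$. Namely, $\cE_i/\cE_{i-1}$ is the saturation of the image and $D_i$ is the divisor of zeros. These homomorphisms are the sections of a rank two bundle $\cV$ with prescribed restriction to $\fn$. Their number is $0$ or $|H^0(X,\cV(-\fn))|$. Moreover
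$$\deg\cV=\deg\cE_{i+1}+\deg\cE_{i-1}-2\deg\cM_i\geq\deg x^{(i+1)}-\deg x^{(i)}.$$
By Riemann--Roch,
$$\ord(c_x)\geq\deg x^{(i+1)}-\deg x^{(i)}-2\deg\fn+2-2g.$$

So on the set of $x$ with $p^m\nmid c_x$ all the differences $\deg x^{(i+1)}-\deg x^{(i)}$ are bounded above. Since $\deg x^{(1)}$ is bounded above, so is every $\deg x^{(j)}$. Their sum is $\deg\cE$, and hence the set is finite.
\end{proof}

\subsection{The behaviour at the cusps}

\begin{lemma}\label{l:decay}
For each $m$ there is a constant $b$ with the following property. Let $\cE$ be an $\fn$-bundle of rank $n$ in which two consecutive Harder--Narasimhan slopes differ by more than $b$. Then $\Eis(\cE)$ lies in the ideal $(p^m,\theta_1,\dots,\theta_{n-1})$ of $B_n$.
\end{lemma}

\begin{proof}
Fix a closed point $z$ and a divisor $D$ with $\dim H^0(X,\cO_X(D))\geq m$. Take $b=2g-2+\deg(\fn+D+z)$. Let $\cF\subset\cE$ be the step of the Harder--Narasimhan filtration at which the gap occurs, and let $r$ be its rank. Put
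$$\cN=\mathcal Hom(\cE/\cF,\cF)(-\fn).$$
The group $H^0(X,\cN)$ acts on the $\fn$-bundle $\cE$ through the automorphisms $1+\nu$. It therefore permutes the admissible flags of each class.

The dual of $H^1(X,\cN(-D-z))$ is $\Hom(\cF,(\cE/\cF)\otimes\Omega^1_X(\fn+D+z))$, which is zero by the choice of $b$. So the global sections of $\cN(-D)$ span its fibre at $z$, and hence also its generic fibre.

Consider an admissible flag with $\cE_r\neq\cF$. In the generic fibre choose $y\in\cE_r\setminus\cF$ and $y'\in\cF\setminus\cE_r$. Some rational section of $\cN$ sends $y$ to $y'$. Hence some $\nu\in H^0(X,\cN(-D))$ does not preserve $\cE_r$. The subgroup $H^0(X,\cO_X(D))\cdot\nu$ of $H^0(X,\cN)$ then meets the stabilizer of the flag trivially. So the length of the orbit is divisible by $q^m$.

Modulo $p^m$ we may therefore keep only the flags with $\cE_r=\cF$. If there is none, then $\Eis(\cE)\equiv0$. Otherwise $\cF$ and $\cE/\cF$ are $\fn$-bundles, and such a flag is a pair of admissible flags in them. Thus $\Eis^0(\cE)\equiv\Eis^0(\cF)\otimes\Eis^0(\cE/\cF)$, and
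$$\Eis(\cE)\equiv\theta_r\cdot\bigl(\Eis(\cF)\otimes\Eis(\cE/\cF)\bigr)\pmod{p^m}.$$
The second factor lies in $B_n$ by Lemma \ref{l:conv}.
\end{proof}

\subsection{A special value}

The following computation is a form of the Gindikin--Karpelevich formula.

\begin{lemma}\label{l:value}
For each $r$ there are an $\fn$-bundle $\cE$ of rank $r$ and an integer $c\geq0$ with $\Eis(\cE)\in q^cB_r^\times$.
\end{lemma}

\begin{proof}
For $r=1$ any $\cE$ will do. Suppose that $\cE'$ is such a bundle of rank $r-1$. Choose $\cL\in\Pic_\fn$ of degree so large that $\Ext^1(\cE',\cL(-\fn))=0$, and put $\cE=\cE'\oplus\cL$.

If $\cE_\bullet$ is admissible, then $\cE_{r-1}$ projects isomorphically to $\cE'$ near $S$. So it is generically the graph of a rational map $\nu:\cE'\to\cL$ which is regular at $S$ and vanishes on $\fn$. In this way the admissible flags of $\cE$ correspond to the pairs $(\cE'_\bullet,\nu)$ with $\cE'_\bullet$ admissible in $\cE'$. If $D_j$ is the polar divisor of $\nu|_{\cE'_j}$, then $\det\cE_j=(\det\cE'_j)(-D_j)$ in $\Pic_\fn$. Hence
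$$[\cE_\bullet]=([\cE'_\bullet],\cL)\cdot\prod_{j=1}^{r-1}[D_j]_j^{-1}[D_j]_{j+1}.$$
The $D_j$ depend only on the principal parts of $\nu$. By the choice of $\cL$, every system of principal parts on $U$ comes from exactly $q^h$ maps $\nu$, where $h=\dim\Hom(\cE',\cL(-\fn))$. So for fixed $\cE'_\bullet$ the sum over $\nu$ is $q^h([\cE'_\bullet],\cL)$ times an Euler product.

Use a basis of $\cE'$ at $w$ adapted to $\cE'_\bullet$. A principal part is then an element $(\nu_1,\dots,\nu_{r-1})$ of $(k_w/\cO_w)^{r-1}$. The multiplicity $d_j$ of $w$ in $D_j$ is the largest order of pole among $\nu_1,\dots,\nu_j$. Given $0=d_0\leq d_1\leq\dots\leq d_{r-1}$, there are $q_w^{d_j}$ choices for $\nu_j$ if $d_j=d_{j-1}$, and $q_w^{d_j}(1-q_w^{-1})$ choices otherwise. Put $y_j=[w]_j^{-1}[w]_r$. Summing over the differences $d_j-d_{j-1}$, we find the local factor
$$\prod_{j=1}^{r-1}\Bigl(1+(1-q_w^{-1})\sum_{d\geq1}(q_w^{r-j}y_j)^d\Bigr)=\prod_{j=1}^{r-1}\frac{1-q_w^{r-j-1}y_j}{1-q_w^{r-j}y_j}.$$
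It does not depend on $\cE'_\bullet$. The product over $w$ of the numerators with $j=r-1$ is $\theta_{r-1}^{-1}$. All the other products have the form $\prod_w(1-q_w^ey_j)^{\pm1}$ with $e\geq1$, and these are units of $B_r$. Therefore $\Eis(\cE)$ is $q^h\Eis(\cE')\otimes[\cL]$ times a unit.
\end{proof}

\subsection{Sums of line bundles}

This subsection is used only for the supersingular part.

\begin{lemma}\label{l:ss}
Let $x\in\Lss$ with $x\notin p\Lss$. There is a discrete $\Lss$-module $\cD$ with $x\cD\neq0$ which, as an $\cH$-module through $\mu$, is a subquotient of $\cC(\F_p)$.
\end{lemma}

\begin{proof}
Let $\fl=(\fn,a)$ be a level and put $b=2g+\deg\fn$. Let $\cY$ be the set of $\cL=(\cL_1,\dots,\cL_n)\in\Pic_\fn^n$ with $\deg\cL_j-\deg\cL_{j+1}\geq b$ for all $j$. The tuple $\cL$ is recovered from the $\fn$-bundle $\bigoplus\cL_j$ through its Harder--Narasimhan filtration. So $\cY/a^\Z$ is a subset of $Y_\fl$. Let $\cD$ be the space of finitely supported functions $\cY/a^\Z\to\F_p$.

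The line bundles $\cL_j\otimes\cL_{j+1}^{-1}(-\fn)$ have degree at least $2g$, so they have no base points. Hence for each $w$ the $\fn$-bundle $\bigoplus\cL_j$ has an upper triangular unipotent automorphism which is a single Jordan block on the fibre at $w$. Its order is a power of $p$, and it fixes exactly one subspace of each dimension in that fibre. Therefore, for $f:Y_\fl\to\F_p$,
$$T_{w,i}f(\cL_1,\dots,\cL_n)=f(\cL_1(w),\dots,\cL_i(w),\cL_{i+1},\dots,\cL_n).$$
Thus restriction makes $\cD$ a quotient of the $\cH$-module of finitely supported functions $Y_\fl\to\F_p$.

Write the monomials in the $t_{w,i}$ as $t^D$, where $D=(D_1,\dots,D_{n-1})$ is a tuple of effective divisors on $U$. Then $t^D$ sends the characteristic function of $\cL$ to that of the tuple $\cL'$ with
$$\cL'_n=\cL_n,\qquad\cL'_j\otimes\cL'^{-1}_{j+1}=\cL_j\otimes\cL_{j+1}^{-1}(-D_j),$$
or to $0$ if $\cL'\notin\cY$. Almost all monomials kill a given function, so $\cD$ is a discrete $\Lss$-module.

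Write $x=\sum c_Dt^D$. Choose $D'$ with $c_{D'}\notin p\Z_p[[\Gamma]]$. Take $\fl$ so deep that $c_{D'}\neq0$ in $\F_p[\Pic_\fn/a^\Z]$ and $\deg D'_j<\deg\fn$ for all $j$. Apply $x$ to the characteristic function of a tuple $\cL$ with all $\deg\cL_j-\deg\cL_{j+1}=b+\deg\fn-1$. The monomials which contribute are those with all $\deg D_j<\deg\fn$. Distinct effective divisors of degree less than $\deg\fn$ have distinct classes in $\Pic_\fn$, since a non-constant function congruent to $1$ modulo $\fn$ has at least $\deg\fn$ poles. So different monomials contribute to different orbits of the group $\Pic_\fn/a^\Z$, which acts freely on $\cY/a^\Z$. The contribution of $D'$ is non-zero, and hence $x\cD\neq0$.
\end{proof}

\subsection{The Eisenstein eigenfunctions}

Put
$$\bar\Lambda_\fn=\Z_p[[\Gamma_\fn^n]]/(\theta_1,\dots,\theta_{n-1}).$$
By compactness $\bar\Lambda=\varprojlim\bar\Lambda_\fn$. The embeddings $\gamma\mapsto\gamma_1$ and $\gamma\mapsto\gamma_i^{-1}\gamma_{i+1}$ express $\Gamma_\fn^n$ as a product of $n$ copies of $\Gamma_\fn$. Therefore
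\begin{equation}\label{e:tensor}
\bar\Lambda_\fn\simeq\Z_p[[\Gamma_\fn]]\ \hat\otimes\ \bigl(\Z_p[[\Gamma_\fn]]/(\theta)\bigr)^{\hat\otimes(n-1)}.
\end{equation}

\begin{lemma}\label{l:flat}
The ring $\bar\Lambda_\fn$ has no $p$-torsion.
\end{lemma}

\begin{proof}
A profinite $\Z_p$-module is torsion free exactly when it is a product of copies of $\Z_p$, and this is preserved by $\hat\otimes$. So by (\ref{e:tensor}) it suffices to treat $\Z_p[[\Gamma_\fn]]/(\theta)$. For this it is enough that $\theta$ is not a zero divisor in $\F_p[[\Gamma_\fn]]$.

Write $\Pic_\fn=G\times u^\Z$ with $G$ finite and $\deg u=1$. The ring $\F_p[[\Gamma_\fn]]$ is finite and free over $\F_p[[u^{\hat\Z}]]$, which is the product of the completions of $\F_p[u,u^{-1}]$ at its maximal ideals. Modulo $p$ the element $\theta$ is a polynomial in $\F_p[G][u]$ with constant term $1$. The determinant of multiplication by $\theta$ is thus a non-zero element of $\F_p[u]$. It is not a zero divisor in $\F_p[[u^{\hat\Z}]]$, so the multiplication is injective.
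\end{proof}

We now put together what was proved about $\Eis$.

\begin{lemma}\label{l:key}
For each modulus $\fn$ there is an integer $c\geq0$ with the following property. For every quotient $R$ of $\bar\Lambda_\fn$ by an open ideal there is $f\in\cC(R)$ such that
\begin{enumerate}
\item $hf=\lambda(h)f$ for all $h\in\cH$;
\item one of the values of $f$ lies in $q^cR^\times$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{l:conv} we may compose $\Eis$ with $B_n\to R$. Let $f$ be the resulting function. Twisting $\cE$ by $a\in\Pic_\fn$ multiplies $\Eis(\cE)$ by $(a,\dots,a)$. As $R$ is finite, $f$ descends to $Y_\fl$ for some $\fl=(\fn,a)$. Up to twist by powers of $a$, only finitely many $\fn$-bundles of rank $n$ have all gaps between consecutive Harder--Narasimhan slopes below a given bound (\cite{hn}). So $f$ has finite support by Lemma \ref{l:decay}. Property (1) is Lemma \ref{l:eigen}. Property (2) holds with the integer $c$ of Lemma \ref{l:value}.
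\end{proof}

\section{Proof of the Main Theorem}\label{s:end}

The maps in (1) and (2) are those of Lemma \ref{l:surj}. They are continuous surjections of compact rings, and they are unique because $\lambda$ and $\mu$ have dense images. It remains to show that they are injective.

Let $x\in\ker\rho$. Fix $\fn$, and take $c$, $R$ and $f$ as in Lemma \ref{l:key}. By Corollary \ref{c:module} the finite module $\cH f=Rf$ is a $\T$-module. Each $T_{w,i}$ acts on it by the unit $\lambda(T_{w,i})$, so $\T$ acts through $\Tord$. Thus $\bar\Lambda$ acts continuously on $Rf$ in two ways, through $\rho$ and through $R$. The two actions agree on the dense subring $\lambda(\cH)$, hence everywhere. It follows that $xf=0$, and so $q^cx=0$ in $R$. Since $c$ does not depend on $R$, we get $q^cx=0$ in $\bar\Lambda_\fn$. By Lemma \ref{l:flat}, $x=0$ in $\bar\Lambda_\fn$. This holds for all $\fn$, so $x=0$ and (1) is proved.

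Let $I=\ker\rho^{\mathrm{ss}}$, and let $\cD$ be any of the modules of Lemma \ref{l:ss}. By Corollary \ref{c:module} it is a $\T$-module. The $T_{w,i}$ with $0<i<n$ are locally nilpotent on it, so $\T$ acts through $\Tss$. As before, the given action of $\Lss$ agrees with the one through $\rho^{\mathrm{ss}}$. Hence $I\cD=0$, and Lemma \ref{l:ss} gives $I\subset p\Lss$. The ring $\Tss$ has no $p$-torsion, so $I=pI$. Therefore $I\subset\bigcap_mp^m\Lss=0$, and (2) is proved.

An open maximal ideal of $\T$ comes from some $\T_\fl$. As $\T_\fl$ is finite and flat over $\Z_p$, the ideal is the kernel of the reduction of a classical eigensystem. So (3) follows from Theorem \ref{t:abe} and Corollary \ref{c:dich}. \qed

\medskip

We end with the consequences mentioned in the introduction. In the first one, the condition on $\det M$ can always be met by a constant twist.

\begin{corollary}\label{c:isoc}
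\begin{enumerate}
\item Let $M$ be an indecomposable convergent $F$-isocrystal of rank $n$ on $U$, with $\det M$ of slope $n(n-1)/2$. Add to $S$ the finitely many places at which the Newton polygon is not the generic one. Then there is a continuous homomorphism $\T\to\cO$ which carries $P_w(Z)$ to $\det(Z-\Phi_w)$ for all $w\notin S$.
\item Every continuous homomorphism $\Tord\to\cO$ arises in this way from an indecomposable convergent $F$-isocrystal on $U$ with slopes $0,\dots,n-1$ at every point.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem \ref{t:slopes} (3), $M$ stays indecomposable when $S$ is enlarged. In case (a) of Corollary \ref{c:dich} the slope filtration gives characters $\chi_1,\dots,\chi_n$. By Lemma \ref{l:indec} they define a continuous homomorphism $\bar\Lambda\to\cO$. In case (b) the numbers $a_{w,i}(M)$ define a continuous homomorphism $\Lss\to\cO$. The Main Theorem now gives (1).

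A continuous homomorphism $\bar\Lambda\to\cO$ is a tuple of characters satisfying condition (2) of Lemma \ref{l:indec}. That lemma gives (2).
\end{proof}

\begin{corollary}\label{c:modp}
Let $\bar\chi_1,\dots,\bar\chi_n:\Gamma\to\bar\F_p^\times$ be continuous characters. There is a classical eigensystem $\pi$, unramified outside $S$, with
\begin{equation}\label{e:modp}
\pi(T_{w,i})\equiv(\bar\chi_1\cdots\bar\chi_i)([w])\qquad(w\notin S,\ 1\leq i\leq n)
\end{equation}
if and only if $(\bar\chi_i^{-1}\bar\chi_{i+1})(\theta)=0$ for $0<i<n$.

If $S$ is allowed to vary and finitely many places are disregarded, then the reductions of the classical eigensystems are exactly the following: the systems {\rm(\ref{e:modp})} with arbitrary $\bar\chi_j$, and the systems in which $T_{w,i}\mapsto0$ for $0<i<n$ and $T_{w,n}$ is given by an arbitrary character.
\end{corollary}

\begin{proof}
Every continuous homomorphism $\T\to\bar\F_p$ factors through some $\T_\fl$, and so lifts to a classical eigensystem. The first claim is therefore the comparison of the $\bar\F_p$-points in part (1) of the Main Theorem. Adding a place $w$ to $S$ multiplies $\theta$ by $1-[w]$. So the condition holds once we add a place at which all the $\bar\chi_j$ are trivial, and such a place exists by Chebotarev's theorem. The rest follows from parts (2) and (3).
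\end{proof}

\begin{corollary}\label{c:dense}
Let $n=2$. For each ordinary classical eigensystem $\pi$ let $\chi_1,\chi_2$ be the characters of its slope filtration, and put $\psi_\pi=\chi_1^{-1}\chi_2$. An element $x\in\Z_p[[\Gamma]]$ is divisible by $\theta$ if and only if $\psi_\pi(x)=0$ for all $\pi$. In particular the ring $\Z_p[[\Gamma]]/(\theta)$ is reduced.
\end{corollary}

\begin{proof}
As in (\ref{e:tensor}), the map $\gamma\mapsto\gamma_1^{-1}\gamma_2$ embeds $\Z_p[[\Gamma]]/(\theta)$ in $\bar\Lambda$. By the Main Theorem $\bar\Lambda=\Tord$. This ring embeds in the product of its classical points, because each $\T_\fl$ does.
\end{proof}

\end{document}
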